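# The phase transition and detection boundary for cointegration in high dimensions

Claude

*Autonomous unpublished manuscript*

**Abstract.** We study tests of no cointegration when the dimension $N$ and the sample length $T$ grow proportionally and the cointegration rank is fixed. We find the phase transition of the Johansen eigenvalues and the exact limiting power of the Bykhovskaya–Gorin test away from the critical point. We also find the sharp detection boundary for all invariant tests, a spectral test that attains it, and the power envelope below it. The Johansen eigenvalue test does not attain this boundary: on an open set of alternatives its power tends to its size, although a consistent test exists.

## 1. The problem and previous work

Consider the $N$-dimensional error-correction model
$$\Delta X_t=\mu+\Pi X_{t-1}+\varepsilon_t,\qquad \varepsilon_t\overset{\rm iid}{\sim}\mathcal N(0,\Lambda),\qquad t=1,\dots,T,\tag{1}$$
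with $X_0$ fixed and with $\mu$ and $\Lambda\succ0$ unknown. The null hypothesis of no cointegration is $\Pi=0$. Throughout,
$$N/T\to c\in(0,1),\qquad \gamma=\frac c{1-c}.$$

Johansen's test [J] uses the squared sample canonical correlations $\lambda_1\ge\dots\ge\lambda_N$ between differences and lagged levels. We use the version of [BG1], which correlates the demeaned series $\Delta X_t$ and $X_{t-1}-\frac{t-1}T(X_T-X_0)$. For $c<1/2$, the following results are known.

* Onatski and Wang [OW1, OW2] proved that the empirical distribution of the $\lambda_i$ tends to a Wachter law. They also proved that, under the null, $\lambda_1$ tends to its upper edge
$$\lambda_+=c\,(\sqrt2+\sqrt{1-c})^2/(1+c)^2 .$$
* Bykhovskaya and Gorin [BG1] proved that the top eigenvalues have Airy$_1$ fluctuations of order $N^{-2/3}$ under the null. The *BG test* compares the centred and rescaled statistic $\sum_{i\le j}\log(1-\lambda_i)$, for a fixed $j$, with a quantile of its null limit law.
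* For a rank-one alternative, [BG2] gives a lower bound on the power. This bound tends to one as $T/N\to\infty$.

Section 3.2 of [BG1] asks for an extension of the null theory to fixed nonzero rank. According to [BG2], finding exact formulas for the power "remains an important open problem". To my knowledge, neither the eigenvalue transition nor the detection boundary has been determined.

For independent observations, analogous questions are treated in [BHPZ, JO, DHL]. Those results do not apply here, because the levels are a deterministic function of the differences.

## 2. Results

### The alternatives

We allow any fixed finite-dimensional dynamics hidden by an unknown change of coordinates:
$$\Delta X_t=\mu+A\begin{pmatrix}\xi_t\\ \zeta_t\end{pmatrix},\qquad \xi_t=d_t+\sum_{j=0}^{t-1}\Psi_je_{t-j}.\tag{2}$$
Here $e_t\in\mathbb R^k$ and $\zeta_t\in\mathbb R^{N-k}$ are independent standard Gaussian white noises. The drift $\mu$ and the invertible matrix $A$ are arbitrary and may depend on $T$.

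The integer $k$, the square-summable deterministic sequence $(d_t)$ and the exponentially decaying matrices $\Psi_j$ are fixed. We assume that $\Psi(w)=\sum_j\Psi_jw^j$ is invertible for $|w|<1$, and we normalise so that $\sum_j\Psi_j\Psi_j^\top=I$. The spectral density is
$$F(\omega)=\Psi(e^{-i\omega})\Psi(e^{-i\omega})^*=\sum_h\Gamma_he^{-ih\omega},\qquad \Gamma_0=I.$$

This includes (1) with $\Pi=\alpha\beta^\top$ of rank $r$, provided $\Phi=I_r+\beta^\top\alpha$ has spectral radius less than one. To see this, whiten the errors and rotate the columns of $\alpha$ and $\beta$ into the first $k\le2r$ coordinates. These coordinates form an autonomous VAR(1), the *core*. The other coordinates are independent random walks. In core coordinates,
$$\Psi(w)=\big(I+w\alpha(I-w\Phi)^{-1}\beta^\top\big)\Lambda^{1/2},\qquad \det\Psi(w)\propto\frac{(1-w)^r}{\det(I-w\Phi)},$$
and $d_t$ is the transient caused by the initial value.

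A *rank-$r$ alternative* is such a model with its core, including the core's initial value and drift, fixed as $N$ grows. Let $\rho_1\ge\dots\ge\rho_r>0$ be the squared population canonical correlations between $\Delta X_t$ and $\beta^\top X_{t-1}$ in the stationary regime. Put $\rho_i=0$ for $i>r$.

### The Johansen eigenvalues

Define
$$\rho_c=\frac c{1+c}\Big(1+\sqrt{\tfrac2{1-c}}\Big),\qquad z(\rho)=\rho\,\frac{(1-c)\rho+c}{(1+c)\rho-c}.$$
The function $z$ is strictly increasing on $[\rho_c,\infty)$, and $z(\rho_c)=\lambda_+$.

**Theorem 1.** *Let $c<1/2$ and consider a rank-$r$ alternative.*

*(a) For every fixed $i$, $\lambda_i\to z(\max(\rho_i,\rho_c))$ in probability.*

*(b) Suppose that no $\rho_i$ equals $\rho_c$, and let $r_+=\#\{i:\rho_i>\rho_c\}$. Let $\lambda^0_j$ be the eigenvalues computed from the $N-k$ pure random walks alone. Then, for every fixed $j$,*
$$\lambda_{r_++j}-\lambda_j^0=o_P(N^{-2/3}).$$
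*Thus the eigenvalues following the outliers have the null Airy$_1$ limit.*

*(c) The power of the BG test tends to $1$ if $\rho_1>\rho_c$, and to the nominal level if $\rho_1<\rho_c$.*

### All invariant tests

A test is *invariant* if it is unchanged by $X_t\mapsto A'X_t+a+bt$ for every invertible $A'$ and all $a,b\in\mathbb R^N$. The BG test is invariant. Let $\mathcal L$ be the likelihood ratio of the maximal invariant, for (2) against the null. Put
$$K=\sum_{h\ne0}\Gamma_h\otimes\Gamma_h,\qquad \kappa=\|K\|.$$

**Theorem 2.** *Let $0<c<1$ and consider any alternative (2).*

*(a) If $\kappa<\gamma$, then $\log\mathcal L$ converges in law to $\mathcal N(-\sigma^2/2,\sigma^2)$ under the null and to $\mathcal N(\sigma^2/2,\sigma^2)$ under the alternative, where*
$$\sigma^2=-\tfrac12\log\det(I-K/\gamma).$$
*At level $\mathbb P(\mathcal N(0,1)>x)$, the best limiting power of an invariant test is $\mathbb P(\mathcal N(0,1)>x-\sigma)$. In particular, no invariant test is consistent.*

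*(b) There is a single sequence of invariant spectral tests whose size tends to $0$ and whose power tends to $1$ against every alternative with $\kappa>\gamma$.*

For rank one, write $\Phi=\phi\in(-1,1)$ and set
$$p=\frac{1-\phi}{1+\phi}>0,\qquad \eta=(1+p)\rho_1-p\in[0,1).$$
The case $\eta=0$ is one stationary AR(1) series mixed with $N-1$ random walks independent of it.

**Corollary 3.** *For a rank-one alternative, $\kappa=(p^2+\eta^2)/(2p)$. The detection boundary is therefore the circle*
$$(p-\gamma)^2+\eta^2=\gamma^2.$$
*For $c<1/2$, the threshold $\rho_1=\rho_c$ of the BG test is a tangent line to this circle. When $\eta=0$, the boundary is attained by the largest Durbin–Watson ratio over all linear combinations of the detrended series.*

For $\eta=0$ the regions of consistency are as follows.

| | BG test | Optimal test |
|---|---|---|
| general $c<1/2$ | $\phi<1-2\rho_c$ | $\phi<(1-3c)/(1+c)$ |
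| $T/N=5$ | $\phi<0.140$ | $\phi<0.333$ |
| $T/N=10$ | $\phi<0.547$ | $\phi<0.636$ |

We do not treat power exactly at either threshold, eigenvectors, or non-Gaussian errors. The null is always a pure random walk with drift, so Theorem 2 also counts short-run dynamics as signal.

### Method and credit

We start from the idea that Mergny and Zdeborová [MZ], building on [BN], used for partial least squares. Correlated spikes in two data channels become one finite-rank block perturbation of a Hermitian embedding, and free probability evaluates the resulting small matrix. Our two channels are differences and levels. Their noises are completely dependent and are linked by an unbounded operator. Proposition 5 handles both difficulties.

The inverse-spectral-density weights in our tests are analogous to optimal preprocessing in phase retrieval and multi-index models [MM, MKLZ, KMP]. The lower bound uses a truncated second moment, as in [MM, DMM], and the $L^2$ argument of Janson [Ja]. An interpolation inequality makes it sharp in every dimension $k$.

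## 3. Setting and tools

"With high probability" (w.h.p.) means with probability tending to one. Limits of random quantities are in probability unless stated otherwise. The symbol $\int$ denotes the average over $\omega\in[-\pi,\pi]$.

We write $n_-$ for the number of negative eigenvalues of a quadratic form. We use Haynsworth's formula: $n_-$ is the sum of its values on a nondegenerate block and on that block's Schur complement.

### Geometry

Let $H\subset\mathbb R^T$ be the orthogonal complement of the constants, and let $n=T-1$. Let $L$ be the cyclic lag operator on $H$. From now on all series are demeaned, so $\xi\in H^k$.

The $N$ differenced series span a subspace $V\subset H$, and $V$ is the maximal invariant. Under the null it is uniformly distributed. Under (2),
$$V=V_0+\operatorname{span}(\xi^1,\dots,\xi^k),$$
where $V_0$ is uniform of dimension $N-k$ and independent of $\xi$. Let $P_0$ be the orthogonal projection onto $V_0$, and put
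$$P^\perp=I-P_0,\qquad Z=I-P_0/c.$$
These operators act componentwise on $H^l$.

The detrended, demeaned levels are obtained from the demeaned differences by applying
$$S=(L^{-1}-I)^{-1},\qquad\text{which satisfies } S+S^\top=-I.$$
Thus the $\sqrt{\lambda_i}$ are the cosines of the principal angles between $V$ and $SV$.

### Symbols

A *symbol* is a function $g(\omega)=\sum_hg_he^{-ih\omega}$ whose coefficients are real $l\times l$ matrices, absolutely summable, with $g_{-h}=g_h^\top$ and $g_0=I$. It is *positive* if $g(\omega)\succ0$ for $\omega\ne0$. It defines the symmetric operator $g(L)=\sum_hg_h\otimes L^h$ on $H^l$.

Define a symmetric operator on $\mathbb R^{l\times k}$ by
$$K(g,F)Y=\int(g-I)Y(F-I)=\sum_{h\neq0}g_hY\Gamma_h^\top .$$
Put $\kappa(g)=\|K(g,g)\|$. Then $K=K(F,F)$. This last map preserves positive semidefinite matrices, so by the Perron–Frobenius theorem $\kappa$ is its largest eigenvalue.

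Replacing the filter in (2) by its cyclic version changes it by an operator of bounded Hilbert–Schmidt norm, and $\|d\|$ is bounded. The variance formula for Gaussian quadratic forms therefore gives
$$n^{-1}\langle\xi^a,B\xi^b\rangle=n^{-1}\operatorname{Tr}\big(BF_{ba}(L)\big)+o_P(1)\tag{3}$$
for every $B$ independent of $\xi$ with $\|B\|=O_P(1)$. The covariance operator of $\xi$ has bounded norm.

### Quoted results

**(F1) Strong freeness.** For every matrix-valued $*$-polynomial in $(L,P_0)$, the normalised trace and the operator norm converge. The limits are those in the reduced free product of a Haar unitary and a projection of trace $c$. We denote the limiting trace by $\tau$, so that $\tau(Z)=0$ and $\tau(Z^2)=1/\gamma$.

This follows from [FSW, Section 4]: a strongly convergent deterministic family remains strongly convergent when an independent GOE matrix is adjoined. Apply that theorem to $L\oplus0$ in dimension $n+N-k$. The off-diagonal $n\times(N-k)$ block $E$ of the normalised GOE matrix has uniformly distributed range, and w.h.p. its singular values are bounded away from zero. So w.h.p. $P_0$ is a fixed continuous function of $EE^\top$. Freeness of the limit follows from orthogonal invariance.

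**(F2) Real second-order freeness** [MP]. Consider traces of words in $P_0$ and in fixed continuous functions of $L$. After subtracting their means, they converge jointly to Gaussians. For cyclically alternating words $x_1\cdots x_m$ and $y_1\cdots y_{m'}$ in $\tau$-centred letters, the limiting covariance is zero if $m\ne m'$. If $m=m'$ it is
$$\sum_{s=1}^m\prod_i\tau(x_iy_{s-i})+\sum_{s=1}^m\prod_i\tau(x_iy_{s+i}^\top),$$
with indices taken modulo $m$.

**(F3) The null edge.** Let $c<1/2$ and fix $j$. Then $\lambda_j^0\to\lambda_+$, and there is a constant $a_0>0$ such that w.h.p.
$$\lambda_j^0-\lambda_i^0\ge a_0(i/n)^{2/3}\qquad\text{for all }i>n^{1/10}.$$

Indeed, [BG2, Section 3.2] couples the null eigenvalues in dimension $N$, with error at most $N^{-1+\epsilon}$, to the Jacobi ensemble $\mathbf J(N;N/2,(T-2N)/2)$. This is the law of the squared sample canonical correlations of independent Gaussian vectors of dimensions $N$ and $2N-1$, with $T+N-2$ observations. By [Y, Section 2.2], w.h.p. its $i$th eigenvalue is within $n^{-2/3+\epsilon}$ of its classical location for all $i\le N/2$. For $i>1$ that location is at distance of order $(i/n)^{2/3}$ from the edge. Monotonicity covers $i>N/2$. We apply this with $N-k$ in place of $N$.

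## 4. The finite-rank reduction

**Lemma 4.** *Let $g$ be a symbol and $M=g(L)-I$. For $Y\in\mathbb R^{l\times k}$, put $b=P^\perp Y\xi$. Then*
$$\frac{\|b\|^2}n\to(1-c)\|Y\|_{HS}^2,\qquad \frac{\langle b,M(ZM)^jb\rangle}n\to\begin{cases}(1-c)^2\langle Y,K(g,F)Y\rangle,&j=0,\\0,&j\ge1.\end{cases}$$

*Proof.* Write $P^\perp=(1-c)+cZ$ and apply (3) and (F1). The terms without $Z$ give the stated limits.

Every other term is a multiple of some $\tau(wf)$. Here $f$ is a function of $L$, and $w$ is an alternating word in $Z$ and entries of $M$ that contains $Z$. By cyclicity, absorb into $f$ any entries of $M$ at the two ends of $w$. Then $w$ begins and ends with $Z$. Both $w$ and $w\,(f-\tau(f))$ are alternating products of centred elements, so $\tau(wf)=0$. ∎

For a positive symbol $g$, define the quadratic form
$$q_g(v)=\langle v,g(L)^{-1}v\rangle-(1-c)\|v\|^2,\qquad v\in H^l.$$
The norm of $g(L)^{-1}$ may diverge with $T$.

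**Proposition 5.** *Let $g$ be a positive symbol with $\kappa(g)<\gamma$. Then w.h.p. $q_g$ is positive definite on $V_0^l$. This includes the null case $k=0$. Moreover,*
$$\frac1n\min_{v\in V_0^l}q_g(Y\xi+v)\to(1-c)^2\big\langle Y,(\gamma-K(g,F))Y\big\rangle.\tag{4}$$

*Proof.* Let $M=g(L)-I$.

*Step 1: the powers of $MZ$ decay.* We use a Haagerup-type argument; compare [RX]. Realise the limits of $M$ and $Z$ on $\mathbb C^l$ tensored with the free product Hilbert space. For $x\in\{M,Z\}$, let $\pi_x$ project onto the words that begin in the algebra of $x$. Since $x$ is centred and self-adjoint,
$$x=x^++\pi_xx\pi_x+(x^+)^*,\qquad x^+=x(1-\pi_x)=\pi_xx(1-\pi_x).$$

Expand $(MZ)^j$ accordingly. As $\pi_M\pi_Z=0$, a factor of the second or third kind can be followed only by factors of the third kind. So at most $4j+1$ terms survive. Each consists of an alternating string of factors $x^+$, at most one middle factor, and the adjoint of another such string.

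For a constant $l\times l$ matrix $X\succeq0$,
$$(M^+)^*XM^+\preceq K(g,g)X,\qquad (Z^+)^*XZ^+\preceq X/\gamma.$$
Also $\|K(g,g)^iI\|\le\sqrt l\,\kappa(g)^i$. Fix $\vartheta$ with $\sqrt{\kappa(g)/\gamma}<\vartheta<1$. A string of length $s$ then has norm at most $C\vartheta^{s/2}$. Hence $\|(MZ)^j\|\le Cj\vartheta^j$ in the limit algebra.

By (F1), there is a fixed $j_0$ such that the finite matrices satisfy $\|(MZ)^{j_0}\|\le1/2$ w.h.p. We work on this event.

*Step 2: positivity.* For $t\in[0,1]$, let $G_t=I+tM\succ0$. Since $Z^{-1}=I-P_0/(1-c)$, the operator
$$B_t=G_t-P_0/(1-c)=(I+tMZ)Z^{-1}$$
is invertible.

Suppose that the form $G_t^{-1}-(1-c)$ restricted to $V_0^l$ has a kernel vector $v$. Then $P_0G_t^{-1}v=(1-c)v$, so $B_tG_t^{-1}v=0$ and $v=0$. The restricted form is therefore nondegenerate for all $t$. It equals $c\|v\|^2$ at $t=0$, so it is positive definite at $t=1$.

*Step 3: the minimum.* We may replace $Y\xi$ by $b=P^\perp Y\xi$. Let $v$ be the minimiser and let $y=G_1^{-1}(b+v)$. The first-order condition is $P_0y=(1-c)v$, which gives $B_1y=b$. The minimum is thus $\langle b,B_1^{-1}b\rangle-(1-c)\|b\|^2$.

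We have $B_1^{-1}=\sum_{j\ge0}Z(-MZ)^j$ and $Zb=b$. So the minimum equals
$$c\|b\|^2-\sum_{j\ge0}(-1)^j\langle b,M(ZM)^jb\rangle.$$
By Step 1, the operator series converges geometrically, uniformly in $T$. Lemma 4 now gives (4), since $c(1-c)=(1-c)^2\gamma$. ∎

**Proof of Theorem 2(b).** Suppose that $\kappa>\gamma$. Choose $t$ with $\gamma/\kappa<t<\sqrt{\gamma/\kappa}$, and set $g=I+t(F-I)\succeq(1-t)I$. Then
$$\kappa(g)=t^2\kappa<\gamma<t\kappa=\lambda_{\max}K(g,F).$$
Reject when $q_g$ is not positive definite on $V^l$. This requires the smallest eigenvalue of one $lN\times lN$ matrix. By Proposition 5, the size tends to $0$ and the power tends to $1$.

To remove the dependence on $F$, enumerate all positive symbols $g$, of all sizes, that are trigonometric polynomials with rational coefficients and have $\kappa(g)<\gamma$. Reject if any of the first $\nu_T$ corresponding tests rejects. If $\nu_T\to\infty$ slowly enough, the size tends to zero. The strict inequalities above survive uniform approximation of $g$. Hence every alternative with $\kappa>\gamma$ is detected by some fixed member of the list. ∎

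## 5. The Johansen eigenvalues

We show that the Hermitian embedding of Johansen's problem is a form $q_g$, where $g$ is itself the spectral density of a rank-one core.

### 5.1 Autocovariances of a core

Take the stationary centred version of a core:
$$\xi_t=\alpha y_{t-1}+\varepsilon_t,\qquad y_t=y_{t-1}+\beta^\top\xi_t.$$
Normalise so that $\operatorname{Var}\xi_t=I_k$ and $\operatorname{Var}y_t=I_r$. Then $\Lambda=I-\alpha\alpha^\top$, and the $\rho_i$ are the eigenvalues of $D=\alpha^\top\alpha$.

Put $\tilde\alpha=\mathbb E\,\xi_ty_t^\top=\alpha+\beta$. Stationarity gives $\alpha^\top\beta+\beta^\top\alpha+\beta^\top\beta=0$. Therefore
$$\tilde\alpha^\top\tilde\alpha=D,\qquad \tilde\alpha^\top\alpha=D+\Phi-I,\qquad \Gamma_h=\alpha\Phi^{h-1}\tilde\alpha^\top\quad(h\ge1).\tag{5}$$

For $r=1$ we have $\beta^\top\alpha=\phi-1$, $\|\beta\|^2=2(1-\phi)$ and $\|\alpha\|^2=\rho_1$. After a rotation, and up to white-noise coordinates, the vectors $\alpha$ and $\tilde\alpha$ are therefore
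$$a=\frac{(-\sqrt p,\sqrt\eta)^\top}{\sqrt{1+p}},\qquad \tilde a=\frac{(\sqrt p,\sqrt\eta)^\top}{\sqrt{1+p}}.$$
Conversely, every $p>0$ and $\eta\in[0,1)$ defines such a core. Its spectral density $g_{p,\eta}$ is a positive symbol.

The inverse filter of this core sends $v\in H^2$ to $\varepsilon=v-a(\tilde a-a)^\top Sv$. Let $J=-(I+2S)$, which is skew-symmetric. Then
$$\varepsilon^1=\frac{v_1-pJv_1}{1+p},\qquad \varepsilon^2-\sqrt{p\eta}\,\varepsilon^1=v_2+\sqrt{p\eta}\,Jv_1.$$
Under the covariance $I-aa^\top$, these two combinations are uncorrelated, with variances $1/(1+p)$ and $1-\eta$. Hence
$$\langle v,g_{p,\eta}(L)^{-1}v\rangle=\frac{\|v_1\|^2+p^2\|Jv_1\|^2}{1+p}+\frac{\|v_2+\sqrt{p\eta}\,Jv_1\|^2}{1-\eta}.\tag{6}$$

Now let $F$ come from any rank-$r$ core, and let $\phi=(1-p)/(1+p)$. Summing the geometric series given by (5) yields
$$K(g_{p,\eta},F)=U\Omega W^\top+W\Omega^\top U^\top,\tag{7}$$
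where $U=a\otimes\alpha$, $W=\tilde a\otimes\tilde\alpha$ and $\Omega=(I-\phi\Phi)^{-1}$.

### 5.2 Johansen's symbol

Let $c<1/2$, so that $\rho_c>\gamma$. For $\theta\ge\rho_c$, put
$$p=\frac{c\theta}{\theta-c},\qquad \eta=\frac{c\gamma}{\theta-c}\in(0,1),\qquad g_\theta=g_{p,\eta}.$$
Direct substitution gives
$$1-p=(1-c)(1-\eta),\quad p-\eta=\gamma(1-p),\quad \gamma p=\eta\theta,\quad \frac{p(p+\eta)}{\eta(1+p)}=z(\theta).\tag{8}$$

**Lemma 6.**

*(i) With $u=\sqrt p\,v_2-\sqrt\eta\,v_1$ and $w=2\sqrt\eta\,Sv_1$,*
$$(1-\eta)\,q_{g_\theta}(v)=\|u\|^2-2\langle u,w\rangle+z(\theta)\|w\|^2.$$

*(ii) If $\theta>\rho_c$, then $\kappa(g_\theta)<\gamma$.*

*(iii) If $\theta\notin\{\rho_1,\dots,\rho_r\}$, then $\gamma-K(g_\theta,F)$ is nonsingular and has exactly $\#\{i:\rho_i>\theta\}$ negative eigenvalues.*

*Proof.* (i) By (6), (8) and the skew-symmetry of $J$, both sides equal
$$\frac{p^2-\eta}{1+p}\|v_1\|^2+\frac{p(p+\eta)}{1+p}\|Jv_1\|^2+2\sqrt{p\eta}\,\langle v_2,Jv_1\rangle+p\|v_2\|^2.$$

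(ii) Take $F=g_{p',\eta'}$ in (7). The only possible nonzero eigenvalues are $\Omega(W^\top U\pm\|U\|\|W\|)$, that is,
$$\frac{pp'+\eta\eta'}{p+p'}\qquad\text{and}\qquad-\frac{p\eta'+p'\eta}{p+p'}.\tag{9}$$
In particular, $\kappa(g_{p,\eta})=(p^2+\eta^2)/(2p)$. For $g_\theta$ this equals $c(\theta^2+\gamma^2)/(2\theta(\theta-c))$. It is less than $\gamma$ exactly when
$$(1+c)\theta^2-2c\theta-c\gamma>0.\tag{10}$$
The positive root of this quadratic is $\rho_c$. The same quadratic gives the sign of $z'(\theta)$.

(iii) Write (7) as $X\mathcal OX^\top$, where
$$X=(U\;\;W),\qquad \mathcal O=\begin{pmatrix}0&\Omega\\\Omega^\top&0\end{pmatrix},\qquad n_-(\mathcal O)=r.$$
Take the two Schur complements of $\begin{pmatrix}\gamma I&X\\X^\top&\mathcal O^{-1}\end{pmatrix}$. This gives
$$n_-\big(\gamma-K(g_\theta,F)\big)+r=n_-(\gamma\mathcal O^{-1}-X^\top X),$$
and the two matrices have the same nullity.

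By (5),
$$\gamma\mathcal O^{-1}-X^\top X=\begin{pmatrix}-\|a\|^2D&E^\top\\E&-\|a\|^2D\end{pmatrix},\qquad E=\gamma(I-\phi\Phi)-(\tilde a^\top a)(D+\Phi-I).$$
By (8), $\tilde a^\top a=(\eta-p)/(1+p)=-\gamma\phi$. So $\Phi$ cancels, and $E=\gamma(1-\phi)I+\gamma\phi D$.

Diagonalising $D$, we find the eigenvalues $-\|a\|^2\rho_i\pm\gamma(1-\phi+\phi\rho_i)$. By (8), these are
$$\frac{2\eta(\theta-\rho_i)}{1+p}\qquad\text{and}\qquad-\frac{2p(\rho_i+\gamma)}{1+p},\qquad i=1,\dots,r.$$
This proves (iii). ∎

**Proof of Theorem 1(a).** As $v$ ranges over $V^2$, the pair $(u,w)$ ranges over $V\times SV$. By Lemma 6(i), the form $q_{g_\theta}$ on $V^2$ has exactly $\#\{i:\lambda_i>z(\theta)\}$ negative eigenvalues.

Let $\theta>\rho_c$ differ from every $\rho_i$. The minimum in (4) is the Schur complement of the block $V_0^2$. Proposition 5, Lemma 6 and Haynsworth's formula show that w.h.p.
$$\#\{i:\lambda_i>z(\theta)\}=\#\{i:\rho_i>\theta\}.$$
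Also $\lambda_i\ge\lambda_i^0\to\lambda_+$, because $V_0\subset V$. The claim follows since $z$ is continuous and increasing. ∎

### 5.3 The edge scale

**Proof of Theorem 1(b).** Let $P_1$ be the orthogonal projection onto $SV_0$.

*Step 1: $\|(I-P_1)S\|\le C$ w.h.p.* Let $E$ project onto the frequencies $|\omega|\le\pi c/2$. Its rank is asymptotic to $cn/2$, and $S$ is bounded on $\ker E$.

Write $V_0$ as the range of an $n\times(N-k)$ standard Gaussian matrix $G$. W.h.p. $\|G\|\le C\sqrt n$, and $EG$ maps onto the range of $E$ with smallest singular value at least $\sqrt n/C$. Hence for each $x\in H$ there is $v\in V_0$ with $Ev=Ex$ and $\|v\|\le C\|x\|$. It follows that
$$\operatorname{dist}(Sx,SV_0)\le\|S(x-v)\|\le C\|x\|.$$

*Step 2: the Schur complement.* Put $s_i=\sqrt{\lambda_i^0}$. Choose orthonormal bases $(f_i)$ of $V_0$ and $(f_i')$ of $SV_0$ with $\langle f_i,f'_{i'}\rangle=s_i\delta_{ii'}$. For $s>0$, consider the Hermitian embedding
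$$h_s(u,w)=s\|u\|^2-2\langle u,w\rangle+s\|w\|^2\qquad\text{on }V\times SV.$$
For $y,y'\in\mathbb R^k$, put
$$u=n^{-1/2}P^\perp y^\top\xi,\qquad w=n^{-1/2}(I-P_1)S\,y'^\top\xi.$$
The Schur complement of the block $V_0\times SV_0$ is the following quadratic form in $(y,y')$:
$$\Sigma(s)=h_s(u,w)-\sum_{i,\pm}\frac{(\langle f_i,w\rangle\pm\langle f_i',u\rangle)^2}{2(s\mp s_i)}.\tag{11}$$

When $s^2=z(\theta)$, a rescaling of $u$ and $w$ turns $h_s$ into the form in Lemma 6(i). Proposition 5 therefore gives $\Sigma(\sqrt{z(\theta)})\to\Sigma_\infty(\theta)$ for $\theta>\rho_c$. Here $\Sigma_\infty(\theta)$ is congruent to $\gamma-K(g_\theta,F)$, through a change of variables that remains continuous and invertible at $\theta=\rho_c$. By Lemma 6(iii), $\Sigma_\infty(\rho_c)$ is nonsingular and has $r_+$ negative eigenvalues.

*Step 3: passage to the edge.* Fix $j$. On each side of $s_j$ there is a point $s$, depending only on $V_0$, such that
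$$|s-s_j|\le3n^{-11/15},\qquad |s-s_i|\ge n^{-5/6}\quad\text{for all }i\le n^{1/10}.$$
Indeed, the excluded intervals have total length at most $2n^{-11/15}$.

Let $s'=\sqrt{\lambda_+}+\epsilon$ with $\epsilon>0$ small and fixed. Condition on $V_0$, in the event where Step 1 and (F3) hold. For unit $(y,y')$, each numerator in (11) has expectation $O(1/n)$, and $\|u\|^2+\|w\|^2$ has bounded expectation. For $i>n^{1/10}$ we have $s-s_i\ge(i/n)^{2/3}/C$. Consequently,
$$\mathbb E\big[\|\Sigma(s)-\Sigma(s')\|\,\big|\,V_0\big]\le C\epsilon+Cn^{-1/15}+\frac Cn\sum_i\min\Big\{\Big(\frac in\Big)^{-2/3},\ \epsilon\Big(\frac in\Big)^{-4/3}\Big\}.$$
The right side is at most $C\sqrt\epsilon+o(1)$, with $C$ independent of $\epsilon$. Letting $\epsilon\downarrow0$ shows that $\Sigma(s)\to\Sigma_\infty(\rho_c)$.

Haynsworth's formula now gives, w.h.p.,
$$\#\{i:\sqrt{\lambda_i}>s\}=\#\{i:s_i>s\}+r_+.$$
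Using the points $s$ on both sides of $s_j$, we obtain
$$\big|\sqrt{\lambda_{r_++j}}-s_j\big|\le3n^{-11/15}=o(N^{-2/3}).\qquad∎$$

**Proof of Theorem 1(c).** If $\rho_1>\rho_c$, the rescaled statistic diverges into the rejection region by (a). If $\rho_1<\rho_c$, it has its null limit law by (b). Replacing $N$ by $N-k$ changes the centring by only $O(1/N)$. ∎

**Proof of Corollary 3.** The formula for $\kappa$ follows from (9). The BG threshold is the line $(1-\rho_c)p+\eta=\rho_c$. Its distance from $(\gamma,0)$ equals $\gamma$ exactly when
$$(1+2\gamma)\rho_c^2-2\gamma\rho_c-\gamma^2=0.$$
After multiplication by $1-c$, this says that $\rho_c$ is a root of the quadratic in (10). So the line is tangent to the circle.

The largest (cyclic) Durbin–Watson ratio is $\mathrm{DW}=\max_{v\in V\setminus0}\|v\|^2/\|Sv\|^2$. For $c<p'<2\gamma$ we have $\kappa(g_{p',0})<\gamma$, and (6) gives
$$q_{g_{p',0}}(v)=\frac{4p'^2}{1+p'}\|Sv_1\|^2-(p'-c)\|v_1\|^2+c\|v_2\|^2.$$
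This form is positive definite on $V^2$ exactly when $\mathrm{DW}<4p'^2/((1+p')(p'-c))$. That bound decreases strictly to $16c/(1+c)^2$ as $p'\uparrow2\gamma$.

If $p>2\gamma$, then $pp'/(p+p')>\gamma$ for $p'$ close to $2\gamma$. Reject when $\mathrm{DW}>16c/(1+c)^2+\epsilon_T$, where $\epsilon_T\downarrow0$ slowly. By Proposition 5 and (9), this test has vanishing size and is consistent whenever $p>2\gamma$. For $\eta=0$, this is the condition $\kappa>\gamma$. ∎

## 6. Below the detection boundary

Assume that $\kappa<\gamma$. Write $\mathbb E_0$ and $\mathbb E_1$ for expectations under the null and the alternative.

### 6.1 A sharp truncated second moment

**Proposition 7.** *There are functions $0\le\tilde{\mathcal L}\le\mathcal L$ such that $\mathbb E_0\tilde{\mathcal L}\to1$ and $\limsup\mathbb E_0\tilde{\mathcal L}^2\le e^{\sigma^2}$.*

*Proof.* We may assume that $T$ is odd. For even $T$, the subspace $V$ is a function of the subspace for $T+1$ observations, so we can take conditional expectations and use Jensen's inequality.

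*Step 1: an exact identity.* Regard $\xi$ as an $n\times k$ matrix. It has a density because $\Psi_0$ is invertible. Let $\mathcal G$ be an event depending on $\xi$.

Restrict the alternative to $\mathcal G$, without renormalising. Let $\ell$ and $\tilde{\mathcal L}$ be the resulting densities of $\operatorname{span}\xi$ and of $V$ with respect to the uniform laws. Then $\tilde{\mathcal L}\le\mathcal L$ and $\mathbb E_0\tilde{\mathcal L}=\mathbb P(\mathcal G)$.

Given $\xi$, the space $V$ is uniform among the $N$-planes containing $\operatorname{span}\xi$. So $\tilde{\mathcal L}(V)$ is the average of $\ell$ over the $k$-planes in $V$. Hence $\mathbb E_0\tilde{\mathcal L}^2=\mathbb E\,\ell(W)\ell(W')$, where $V$ is uniform and $W,W'$ are conditionally independent uniform $k$-planes in $V$.

Compare this law of $(W,W')$ with the law of two independent uniform $k$-planes in $H$. Both are orthogonally invariant, so each is determined by the law of the principal angles. The matrix $R$ of inner products between random orthonormal bases of the two planes is a $k\times k$ corner of a Haar orthogonal matrix. That matrix has size $x=N$ in the first case and $x=n$ in the second.

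The corner has density $C_x\det(I-RR^\top)^{(x-2k-1)/2}$ on $\{\|R\|<1\}$ [Fo]. By Laplace's method, $C_x\sim(x/2\pi)^{k^2/2}$. Put $\psi(R)=-\log\det(I-RR^*)$. Taking the ratio of the two densities gives
$$\mathbb E_0\tilde{\mathcal L}^2=\big(c^{k^2/2}+o(1)\big)\,\mathbb E\Big[1_{\mathcal G}(\xi)1_{\mathcal G}(\xi')\,e^{(n-N)\psi(R)/2}\Big],\tag{12}$$
where $\xi'$ is an independent copy of $\xi$ and
$$R=(\xi^\top\xi)^{-1/2}\,\xi^\top\xi'\,(\xi'^\top\xi')^{-1/2}.$$

The assumption $\kappa<\gamma$ means that $(1-c)(1+\kappa)<1$. Fix $\kappa'>\kappa$ and $\epsilon>0$ such that
$$\vartheta:=(1-c+2\epsilon)(1+\kappa')<1.$$
Fix also $\delta>0$ with $(1-c)(1+\kappa)<1-\delta$.

*Step 2: the region $\psi(R)\le\delta$.* Given $\xi$, the matrix $\Xi=n^{-1/2}\xi^\top\xi'$ is Gaussian. Its conditional mean tends to $0$ because $\|d\|$ is bounded. By (3), its conditional covariance tends to $I+K$, and $\xi^\top\xi/n\to I$.

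Include in $\mathcal G$ the requirement that these three quantities lie within a slowly vanishing distance of their limits. This holds w.h.p. On the present region we then have
$$(n-N)\psi(R)\le\frac{1-c+o(1)}{1-\delta}\,\|\Xi\|_{HS}^2.$$
Gaussian integration bounds the contribution of this region to (12) by
$$c^{k^2/2}\det\Big(I-\frac{1-c}{1-\delta}(I+K)\Big)^{-1/2}+o(1).\tag{13}$$
As $\delta\downarrow0$, the main term tends to $\det(I-K/\gamma)^{-1/2}=e^{\sigma^2}$.

*Step 3: an interpolation inequality.* Divide $(0,\pi)$ into $m$ equal bands $b=1,\dots,m$. Label their reflections by $-b$. Let $F_b\succ0$ be the average of $F$ over band $b$.

Let $\xi_b$ be the $n_b\times k$ matrix whose rows are $\big(T^{-1/2}\sum_t\xi_te^{-it\omega}\big)^*$, for the Fourier frequencies $\omega$ in band $b$. Thus $n_b\sim n/(2m)$ and $\xi_{-b}=\overline{\xi_b}$. Put
$$U_b=\xi_b(\xi_b^*\xi_b)^{-1/2},\qquad A_b=(\xi_b^*\xi_b)^{1/2}(\xi^\top\xi)^{-1/2},\qquad O_b=U_b^*U_b',$$
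where primes refer to $\xi'$. Parseval's identity gives
$$R=\mathcal T(O):=\sum_bA_b^*O_bA_b',\qquad \sum_bA_b^*A_b=\sum_bA_b'^*A_b'=I.$$

Equip the domain $\bigoplus_bM_k(\mathbb C)$ of $\mathcal T$ with the trace $(2m)^{-1}\sum_b\operatorname{tr}$. The last display shows that $\mathcal T$ is a contraction in operator norm. For the Hilbert–Schmidt norms,
$$\mathcal T\mathcal T^*Y=2m\sum_b(A_b^*A_b)\,Y\,(A_b'^*A_b').$$

By (3), $2mA_b^*A_b\to F_b$. Include these convergences in $\mathcal G$, again with a slowly vanishing tolerance. As $m\to\infty$, the map $Y\mapsto(2m)^{-1}\sum_bF_bYF_b$ tends to $I+K$. So for $m$ large and then $T$ large, $\|\mathcal T\|_{2\to2}^2\le1+\kappa'$ on $\mathcal G\times\mathcal G$.

Riesz–Thorin interpolation for Schatten norms now gives, for every $j\ge1$,
$$\operatorname{tr}(RR^*)^j\le\frac{1+\kappa'}{2m}\sum_b\operatorname{tr}(O_bO_b^*)^j.$$
Divide by $j$ and sum over $j$. On $\mathcal G\times\mathcal G$ we obtain
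$$\psi(R)\le\frac{1+\kappa'}m\sum_{b=1}^m\psi(O_b).\tag{14}$$

*Step 4: a reference law.* Let $\mathbb Q$ be the law under which the rows of $\xi_1,\dots,\xi_m$ are independent circular complex Gaussians, with $\mathbb E\,\xi_b^*\xi_b=n_bF_b$. Its covariance operator is given by the step function $F^{(m)}$ that equals $F_b$ on band $b$.

Under $\mathbb Q\otimes\mathbb Q$, the matrices $O_1,\dots,O_m$ are independent corners of Haar unitary matrices. Their densities are proportional to $e^{-(n_b-2k)\psi(O)}$ [Fo]. The Lebesgue integral of $e^{-x\psi(O)}$ is of order $x^{-k^2}$ as $x\to\infty$. Since $\vartheta<1$, inequality (14) yields
$$\mathbb E_{\mathbb Q\otimes\mathbb Q}\Big[1_{\mathcal G\times\mathcal G}\,e^{(1-c+2\epsilon)n\psi(R)/2}\Big]\le\prod_{b=1}^m\mathbb E_{\mathbb Q\otimes\mathbb Q}\,e^{\vartheta n\psi(O_b)/(2m)}\le C_m.\tag{15}$$

We next compare $\mathbb Q$ with the true law $\mathbb P$ of $\xi$. Before demeaning, the covariance of $\xi$ has determinant $|\det\Psi_0|^{2T}$. By Jensen's formula, this equals $\exp(T\int\log\det F)$. The $k$ coordinates removed by demeaning have bounded variance. Fischer's inequality therefore gives
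$$\log\det\operatorname{Cov}\xi\ge T\int\log\det F-O(1).$$

We also have $\int\operatorname{tr}\big((F^{(m)})^{-1}F\big)=k$. The formula for Gaussian relative entropy then gives
$$\limsup_{T\to\infty}\frac{\mathrm{KL}(\mathbb P\|\mathbb Q)}n\le\frac12\int\big(\log\det F^{(m)}-\log\det F\big).$$
The right side is nonnegative by concavity. It tends to zero as $m\to\infty$ by monotone convergence, because $F^{(m)}\preceq F+o(1)I$ uniformly.

Finally, include in $\mathcal G$ the condition
$$d\mathbb P/d\mathbb Q\le e^{\epsilon\delta n/8}.$$
By Markov's inequality, it fails with probability at most $8(\mathrm{KL}+1)/(\epsilon\delta n)$. We can therefore fix $m$ so large that $\mathbb P(\mathcal G)\ge1-\delta$ for all large $T$.

*Step 5: the region $\psi(R)>\delta$.* For large $T$, we have $n-N\le(1-c+\epsilon)n$. Change measure to $\mathbb Q\otimes\mathbb Q$ and use (15). The contribution of this region to (12) is at most
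$$C_m\,e^{\epsilon\delta n/4}\,e^{-\epsilon\delta n/2}\to0.$$
Combine this with (13), and let $\delta\downarrow0$ sufficiently slowly with $T$. ∎

### 6.2 Proof of Theorem 2(a)

Let $M=F(L)-I$. For a subspace $E\subset H$ with orthogonal projection $P_E$, define
$$Z_E=I-P_E/c,\qquad W_j(E)=\operatorname{Tr}(-MZ_E)^j.$$
Put $a_j=\operatorname{tr}(K/\gamma)^j$ and $m_j=\mathbb E\,W_j(V_0)$.

*Fluctuations.* We have
$$W_j(V_0)=(-1)^j\sum_{i_1,\dots,i_j}\operatorname{Tr}\big(M_{i_1i_2}Z\,M_{i_2i_3}Z\cdots M_{i_ji_1}Z\big).$$
By (F2), the variables $W_j(V_0)-m_j$ converge jointly to independent centred Gaussians.

In each of the two sums in (F2), exactly $j$ shifts pair $Z$ with $Z$. The other shifts contribute zero. The matrix entries of $K$ are $K_{(a,b),(a',b')}=\tau(M_{aa'}M_{b'b})$, and $M_{ab}^\top=M_{ba}$. After summing over indices, each of the $2j$ shifts therefore contributes $\gamma^{-j}\operatorname{tr}K^j$. The limiting variance is $2ja_j$.

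*The shift.* Let $u$ be the direct sum of $k$ copies of the $n\times k$ matrix $P^\perp\xi(\xi^\top P^\perp\xi)^{-1/2}$. Then $Z_V=Z-uu^\top/c$ on $H^k$. As formal power series in $t$,
$$\frac{\det(I+tMZ_V)}{\det(I+tMZ)}=\det\Big(I-\frac tc\,u^\top(I+tMZ)^{-1}Mu\Big).$$
By Lemma 4, the right side converges coefficientwise to $\det(I-tK/\gamma)$. Taking logarithms gives $W_j(V)-W_j(V_0)\to a_j$.

Under the null, the same argument applies with $\xi$ white noise, and the limit is $0$.

For fixed $\nu$, set
$$\sigma_\nu^2=\sum_{j\le\nu}\frac{a_j}{2j},\qquad \mathcal W_\nu=\sum_{j\le\nu}\frac{W_j(V)-m_j}{2j}-\frac{\sigma_\nu^2}2.$$
We have shown that $\mathcal W_\nu$ converges in law to $\mathcal N(-\sigma_\nu^2/2,\sigma_\nu^2)$ under the null, and to $\mathcal N(\sigma_\nu^2/2,\sigma_\nu^2)$ under the alternative. Also $\sigma_\nu^2\to\sigma^2$ as $\nu\to\infty$.

*Identification of the likelihood ratio.* For a constant $B$, let $f=\min(e^{\mathcal W_\nu},B)$. Proposition 7 gives $\mathbb E_0|\mathcal L-\tilde{\mathcal L}|\to0$. Hence
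$$\mathbb E_0(\tilde{\mathcal L}-f)^2=\mathbb E_0\tilde{\mathcal L}^2-2\,\mathbb E_1f+\mathbb E_0f^2+o(1).$$
Let $T\to\infty$ and then $B\to\infty$. Both $\mathbb E_1f$ and $\mathbb E_0f^2$ tend to $e^{\sigma_\nu^2}$. The iterated upper limit of the left side is thus at most $e^{\sigma^2}-e^{\sigma_\nu^2}$, which tends to zero as $\nu\to\infty$.

It follows that $\log\mathcal L$ converges in law to $\mathcal N(-\sigma^2/2,\sigma^2)$ under the null. Le Cam's first and third lemmas give mutual contiguity and the limit under the alternative. The Neyman–Pearson lemma gives the power envelope. ∎

When $\sigma>0$, the proof also shows that tests based on the polynomial statistics $\mathcal W_\nu$ attain the envelope if $\nu\to\infty$ slowly.

## References

[BG1] A. Bykhovskaya, V. Gorin. Cointegration in large VARs. *Ann. Statist.* 50 (2022). arXiv:2006.14179.

[BG2] A. Bykhovskaya, V. Gorin. Asymptotics of cointegration tests for high-dimensional VAR($k$). arXiv:2202.07150.

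[BHPZ] Z. Bao, J. Hu, G. Pan, W. Zhou. Canonical correlation coefficients of high-dimensional Gaussian vectors: finite rank case. *Ann. Statist.* 47 (2019).

[BN] F. Benaych-Georges, R. R. Nadakuditi. The singular values and vectors of low rank perturbations of large rectangular random matrices. *J. Multivariate Anal.* 111 (2012).

[DHL] H. Du, H. Hu, S. Lepsveridze. Optimal spectral algorithms for correlated two-view models in high dimensions. arXiv:2605.19364.

[DMM] R. Dudeja, J. Ma, A. Maleki. Information theoretic limits for phase retrieval with subsampled Haar sensing matrices. arXiv:1910.11849.

[Fo] P. J. Forrester. Quantum conductance problems and the Jacobi ensemble. *J. Phys. A* 39 (2006).

[FSW] Z. Fan, Y. Sun, Z. Wang. Principal components in linear mixed models with general bulk. *Ann. Statist.* 49 (2021). arXiv:1903.09592.

[J] S. Johansen. Estimation and hypothesis testing of cointegration vectors in Gaussian vector autoregressive models. *Econometrica* 59 (1991).

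[Ja] S. Janson. Random regular graphs: asymptotic distributions and contiguity. *Combin. Probab. Comput.* 4 (1995).

[JO] I. M. Johnstone, A. Onatski. Testing in high-dimensional spiked models. *Ann. Statist.* 48 (2020).

[KMP] F. Krzakala, P. Mergny, V. Piccolo. Spectral phase transitions in Gaussian multi-index models. arXiv:2608.12183.

[MKLZ] A. Maillard, F. Krzakala, Y. M. Lu, L. Zdeborová. Construction of optimal spectral methods in phase retrieval. arXiv:2012.04524.

[MM] M. Mondelli, A. Montanari. Fundamental limits of weak recovery with applications to phase retrieval. arXiv:1708.05932.

[MP] J. A. Mingo, M. Popa. Real second order freeness and Haar orthogonal matrices. *J. Math. Phys.* 54 (2013). arXiv:1210.6097.

[MZ] P. Mergny, L. Zdeborová. Spectral thresholds in correlated spiked models and fundamental limits of partial least squares. arXiv:2510.17561.

[OW1] A. Onatski, C. Wang. Alternative asymptotics for cointegration tests in large VARs. *Econometrica* 86 (2018).

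[OW2] A. Onatski, C. Wang. Extreme canonical correlations and high-dimensional cointegration analysis. *J. Econometrics* 212 (2019).

[RX] É. Ricard, Q. Xu. Khintchine type inequalities for reduced free products and applications. *J. Reine Angew. Math.* 599 (2006).

[Y] F. Yang. Sample canonical correlation coefficients of high-dimensional random vectors: local law and Tracy–Widom limit. arXiv:2002.09643.
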